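\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\CC}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\UU}{{\mathbb U}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\LL}{{\mathbb L}_{K3}}
\newcommand{\hh}{{\bf h}}
\newcommand{\ff}{{\bf f}}
\newcommand{\ee}{{\bf e}}
\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Ecal}{{\mathcal E}}
\newcommand{\Fcal}{{\mathcal F}}
\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Scal}{{\mathcal S}}
\newcommand{\Vcal}{{\mathcal V}}
\newcommand{\Zcal}{{\mathcal Z}}
\newcommand{\vir}{{\rm vir}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\Tr}{{\rm Tr}}

\begin{document}

\title{Borcherds products as resultants}
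\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify an infinite sequence of independent Borcherds products of dimension $18$ with explicit quotients of resultants of quadrics. The elliptic modular forms of which they are the lifts arise from the mirror map of the elliptic quartic curve. This gives closed formulas for the equations of infinitely many Noether--Lefschetz divisors. Up to powers, the quasi-pullbacks of these products generate all Borcherds products of dimension $3$ to $9$, and all Borcherds products of every level on the period domain of Enriques surfaces.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Borcherds \cite{B} lifted weakly holomorphic elliptic modular forms to automorphic forms on domains of type IV with infinite product expansions. On a period domain, such a \emph{Borcherds product} becomes an algebraic function of the coefficients of the defining equations, and one would like to know which function it is. The prototype is the identity between $\eta^{24}$ and the discriminant of a Weierstrass cubic. Kawaguchi, Mukai and Yoshikawa \cite{KMY} solved the problem for the Borcherds $\Phi$-function of Enriques surfaces: up to a period, $\Phi^2$ is a product of two resultants of ternary quadrics.

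A domain carries infinitely many independent Borcherds products, however. The algebraic formulas known to us concern a few products with simple divisors, such as discriminants and coefficients of normal forms (cf.\ \cite{BKPS}, \cite{KMY}, \cite{CMW}). Nor do these formulas account for the elliptic modular form that is being lifted. Ma and Yoshikawa \cite{MY} ask for a geometric meaning of this form for the products that occur in analytic torsion. In this paper we construct infinitely many Borcherds products by elimination theory, in a way that exhibits the elliptic modular form, and we show that they generate all the others in a range of dimensions.

Let $\Vcal\cong\CC^{40}$ be the space of quadruples $Q=(Q_1,Q_2,Q_3,Q_4)$ of quadratic forms in $x=(x_0,\ldots,x_3)$. With $u$ an affine coordinate on $\PP^1$, set
$$
X_Q=\{Q_1(x)+uQ_2(x)=Q_3(x)+uQ_4(x)=0\}\subset\PP^1\times\PP^3 .
$$
When it is smooth, $X_Q$ is a $K3$ surface fibred over $\PP^1$ in quartic curves of genus one. In the chart $x_0=1$, let
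$$
\omega_Q={\rm Res}\,\frac{du\wedge dx_1\wedge dx_2\wedge dx_3}{(Q_1+uQ_2)(Q_3+uQ_4)}.
$$
A marking makes $\omega_Q$ a point of the cone over the period domain of the lattice
$$
\TT=\langle4\rangle\oplus\langle-4\rangle\oplus\UU\oplus\EE_8\oplus\EE_8
$$
of signature $(2,18)$.

Substitute for $x$ a vector $x(u)$ of four polynomials of degree at most $n$. The two equations become polynomials of degree $2n+1$ in $u$. Their coefficients are $4n+4$ quadratic forms in the $4n+4$ coefficients of $x(u)$. Let $R_n(Q)$ be the resultant of these forms, and put $R_{-1}=1$. Thus $R_0$ is the resultant of $Q_1,\ldots,Q_4$. The polynomial $R_n$ has degree $2(n+1)16^{n+1}$. It is not zero, because for $Q=(x_0^2,x_1^2,x_2^2,x_3^2)$ the only solution is $x(u)=0$.

On the modular side, put $q=e^{2\pi i\tau}$ and
$$
t=\frac{\eta(\tau)^8\eta(4\tau)^{16}}{\eta(2\tau)^{24}}=q-8q^2+\cdots,
\qquad
f_n=t^{-n}\,\frac{\eta(\tau)^4\eta(2\tau)^4}{\eta(4\tau)^{24}} .
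$$
Let $\Psi_n$ be the Borcherds lift of $f_n$ to the lattice $\TT$ (cf.\ Sect.~\ref{subsec:Psi}). Its weight is $16^{n+1}$.

\begin{theorem}\label{thm:1}
For every $n\geq0$ there is a constant $C_n\neq0$ such that
$$
\Psi_n(\omega_Q)=C_n\,\frac{R_n(Q)}{R_{n-1}(Q)^{16}}
$$
as meromorphic functions of $Q$. A change of marking multiplies $C_n$ by a number of absolute value one.
\end{theorem}

The degree of a section of $X_Q\to\PP^1$ is its degree in $\PP^3$. Let $\Zcal_k$ be the reduced sum of the prime divisors of $\Vcal$ whose general member has a section of degree $k$. These are Noether--Lefschetz divisors.

\begin{theorem}\label{thm:2}
The following equality of formal series with coefficients in the group of divisors of $\Vcal$ holds:
$$
\sum_{k\geq0}\Zcal_k\,q^{k+7/2}
=\frac{\eta(2\tau)^{16}\eta(4\tau)^{16}}{\eta(\tau)^{12}}\,(1-16t)^2\sum_{n\geq0}{\rm div}(R_n)\,t^n .
$$
\end{theorem}

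For instance, $\Zcal_0$, $\Zcal_1$, $\Zcal_2$ are defined by the polynomials
$$
R_0,\qquad R_1/R_0^{20},\qquad R_2R_0^{202}/R_1^{28},
$$
of degrees $32$, $384$, $2368$. The \emph{degrees} of Noether--Lefschetz divisors are known to be coefficients of modular forms; see Maulik--Pandharipande \cite{MP}. Theorem~\ref{thm:2} gives the \emph{equations} of the $\Zcal_k$.

For a lattice $L$ of signature $(2,m)$ and an isometric embedding $j\colon L\otimes\QQ\to\TT\otimes\QQ$, let $\Psi_n|j$ be the quasi-pullback of $\Psi_n$. It is the restriction of $\Psi_n$ to the period domain of $L$, or its leading coefficient along that domain if the restriction is $0$ or $\infty$.

\begin{theorem}\label{thm:3}
Let $L$ be an even lattice of signature $(2,m)$. Assume that $3\leq m\leq9$, or that $m=10$ and $L$ is isometric over $\QQ$ to the Enriques lattice $\UU\oplus\UU(2)\oplus\EE_8(2)$. For every Borcherds product $\Psi$ of $L$ there are integers $M>0$, $a_i$, $n_i\geq0$, embeddings $j_i$ and a constant $C\neq0$ such that
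$$
\Psi^M=C\prod_{i=1}^r(\Psi_{n_i}|j_i)^{a_i}.
$$
\end{theorem}

There is no restriction on the discriminant of $L$ or on the divisor of $\Psi$. By Theorem~\ref{thm:1}, a power of any of these Borcherds products is a monomial in resultants of quadrics and their leading coefficients. We do not evaluate the constants $C_n$, and we do not know whether Theorem~\ref{thm:3} holds for larger $m$.

The main point of the proof is that $R_n$ vanishes to high order along $\Zcal_k$ for $k<n$, because a section can be multiplied by any polynomial of degree $n-k$. We compute these excess multiplicities by degenerating $\PP^1$ to a nodal curve. Their generating series is multiplied by a fixed series $\widetilde q(t)$ when $k$ increases by one, and $\widetilde q(t)$ turns out to be the inverse function of $t(q)$, that is, the mirror map of the intersection of two quadrics in $\PP^3$. Thus the coefficients of $q^{-k-7/2}$ in $f_n$, for $k\geq0$, are differences of intersection multiplicities, and $f_n$ lives on the modular curve mirror to the fibre of $X_Q$. The principle that base points of polynomial maps produce the mirror map is due to Morrison--Plesser \cite{MoP} and Givental \cite{Gi}, and was made systematic by Ciocan-Fontanine and Kim \cite{CK}. We use the spaces of quasimaps of \cite{CKM}, but no wall-crossing theorem.

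The paper is arranged as follows. In Section 2 we define $\Psi_n$. In Section 3 we find its divisor on $\Vcal$. In Section 4 we study the excess multiplicities. In Section 5 we prove Theorems~\ref{thm:1} and~\ref{thm:2}. In Section 6 we prove Theorem~\ref{thm:3}.

\section{The Borcherds products $\Psi_n$}

We write $\ee(z)=e^{2\pi iz}$, $T=\binom{1\ 1}{0\ 1}$ and $S=\binom{0\ -1}{1\ \ \,0}$. The lattice $\UU$ is the hyperbolic plane, $\EE_8$ is negative definite, and $\LL=\UU^3\oplus\EE_8^2$.

\subsection{Borcherds lifts}
For a rational quadratic space $V$, let $\Scal(V)$ be the space of complex functions on $V$ that are supported on a lattice and periodic under a smaller lattice. It is the union of the spaces $\CC[D_L]$ of functions on $D_L=L^\vee/L$, where $L$ runs over the even lattices of $V$. It carries the Weil representation $\rho$ of $Mp_2(\ZZ)$, normalized as in \cite{B}: $\rho(T)$ is multiplication by $\ee(\lambda^2/2)$, and $\rho(S)$ is a finite Fourier transform.

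Let $L$ have signature $(2,m)$, and let $\Omega_L^+$ be a component of
$$
\{[z]\in\PP(L\otimes\CC);\ \langle z,z\rangle=0,\ \langle z,\bar z\rangle>0\}.
$$
An \emph{input} is a weakly holomorphic modular form $F=\sum_r c(r,\cdot)q^r$ of weight $1-m/2$ and type $\rho$, with values in $\CC[D_L]$, such that $c(r,\lambda)\in\ZZ$ for $r\leq0$. By \cite[Th.~13.3]{B}, its Borcherds product is a meromorphic function on the cone over $\Omega_L^+$. It is homogeneous of degree $-c(0,0)/2$, and its divisor is
\begin{equation}\label{eq:B}
\sum_{\lambda\in L^\vee/\pm1,\ \lambda^2<0}c(\lambda^2/2,\lambda)\,\lambda^\perp .
\end{equation}
It transforms by a unitary character under the isometries of $L$ that preserve $\Omega_L^+$ and act trivially on $D_L$.

Suppose that a rational isometric embedding $j$ maps one such domain into another. Only finitely many components $\lambda^\perp$ of the divisor of a Borcherds product $\Psi$ contain the image. Dividing $\Psi$ by the corresponding powers of the linear forms $\langle\lambda,\cdot\rangle$ and restricting, we get the quasi-pullback $\Psi|j$. It is automorphic for an arithmetic group (cf.\ \cite{BKPS}, \cite{Ma}).

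\subsection{Modular forms of level four}
Set
$$
A=\Bigl(\sum_{r\in\ZZ}q^{r^2}\Bigr)^2=\frac{\eta(2\tau)^{10}}{\eta(\tau)^4\eta(4\tau)^4},
\qquad
I(t)=\sum_{n\geq0}\binom{2n}{n}^2t^n .
$$
Since $16t$ is Legendre's $\lambda$-function at $2\tau$, Jacobi's classical identities read
\begin{equation}\label{eq:Jacobi}
A=I(t),\qquad \frac{dq}{q}=\frac{dt}{t(1-16t)A^2}.
\end{equation}
The form $tA^2$ is holomorphic of weight $2$ for $\Gamma_1(4)$, with a simple zero at $\infty$. We write
$$
f_n=\sum_{k\leq n}c_n(k)\,q^{-k-7/2},\qquad
\widehat f=q^{7/2}f_0=1-4q+\cdots,\qquad g_n(\tau)=f_n(\tau/4).
$$

Let $\Gamma\subset SL_2(\ZZ)$ be the group of matrices congruent to $\binom{1\ 0}{*\ 1}$ modulo $4$. It acts freely on the upper half-plane $\mathfrak H$ and is generated by $T^4$ and $STS^{-1}$. The twelve cosets $\Gamma\backslash SL_2(\ZZ)$ are represented by
\begin{equation}\label{eq:cosets}
\pm T^r\quad(0\leq r\leq3),\qquad\pm S,\qquad\pm T^2S .
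\end{equation}
The function $t(\tau/4)$ identifies the compact modular curve of $\Gamma$ with $\PP^1$. Its values at the cusps $\infty,0,2$ are $0,1/16,\infty$. The transformation law of $\eta$ gives, in weight $-8$,
\begin{equation}\label{eq:cusps}
g_n|S\in64\cdot16^n+q\CC[[q]],\qquad
g_n|T^2S\in16i\,(-256)^nq^{n-1/2}(1+q\CC[[q]]).
\end{equation}
Hence $g_n$ is modular for $\Gamma$, with the character $\chi$ given by $\chi(T^4)=-1$ and $\chi(STS^{-1})=1$.

\subsection{The lift to the lattice $\TT$}\label{subsec:Psi}
Fix a primitive sublattice $\ZZ\hh+\ZZ\ff\subset\LL$ with $\hh^2=\hh\cdot\ff=4$ and $\ff^2=0$. Its orthogonal complement is $\TT$. Every $\lambda\in\TT^\vee$ is the projection of some $D\in\LL$. If $a=D\cdot\hh$ and $d=D\cdot\ff$, then
\begin{equation}\label{eq:norm}
\lambda^2=D^2-\tfrac14(2ad-d^2),
\end{equation}
and $\lambda\mapsto(a,d)$ identifies $D_\TT$ with $(\ZZ/4)^2$. Set
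$$
\Sigma_k=\{\lambda\in\TT^\vee;\ d\equiv1,\ \lambda^2=-\tfrac14(2k+7)\},\qquad
\Sigma'=\{\lambda\in\TT^\vee;\ d\equiv2,\ \lambda^2=-1\}.
$$
A vector with $d\equiv1$ is the projection of a unique $D$ with $D\cdot\ff=1$ and $D^2=-2$. It lies in $\Sigma_k$ for $k=D\cdot\hh$.

Let $v$ be the characteristic function of $\Sigma=\bigcup_{k\in\ZZ}\Sigma_k=\{d\equiv1\}$. By \eqref{eq:norm}, the translates of $v$ are the following functions of $(a,d)$:
\begin{equation}\label{eq:translates}
\begin{gathered}
\rho(T^r)^{-1}v=\delta_{d,1}\,\ee\bigl(r(2a-1)/8\bigr),\\
\rho(S)^{-1}v=\delta_{d,0}\,i^{-a},\qquad
\rho(T^2S)^{-1}v=\delta_{d,2}\,i^{1-a}.
\end{gathered}
\end{equation}
The matrix $-1$ acts by $\lambda\mapsto-\lambda$. Since the subgroup $\{d=0\}$ is isotropic, $\rho(\gamma)v=\chi(\gamma)v$ for $\gamma\in\Gamma$. Therefore
$$
F_n=\frac14\sum_{\gamma\in\Gamma\backslash SL_2(\ZZ)}(g_n|\gamma)\,\rho(\gamma)^{-1}v
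$$
is modular of weight $-8$ and type $\rho$. By \eqref{eq:cosets}, \eqref{eq:cusps} and \eqref{eq:translates}, it is an input with $c(0,0)=2\cdot16^{n+1}$. We define $\Psi_n$ to be its Borcherds product. The same formulas give
\begin{equation}\label{eq:divPsi}
{\rm div}\,\Psi_n=\sum_{k\leq n}c_n(k)\sum_{\lambda\in\Sigma_k}\lambda^\perp
-8\,\delta_{n,0}\sum_{\lambda\in\Sigma'/\pm1}i^{a}\,\lambda^\perp ,
\end{equation}
where $a$ is even on $\Sigma'$.

\section{The divisor of $\Psi_n$ on the space of quadrics}

Let $\Vcal^o\subset\Vcal$ be the set of $Q$ for which $X_Q$ is a smooth surface. A \emph{marking} is an isometry $H^2(X_Q,\ZZ)\cong\LL$ that sends the classes of $\Ocal(0,1)$ and $\Ocal(1,0)$ to $\hh$ and $\ff$, and sends $[\omega_Q]$ into $\Omega_\TT^+$. For a nodal surface we use the minimal resolution. We call $\lambda\in\TT^\vee$ \emph{algebraic} if $\langle\lambda,\omega_Q\rangle=0$.

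The Koszul resolution shows that $X_Q$ is embedded by the complete systems $|\ff|$ and $|\hh|$. It also shows that the forms of bidegree $(1,2)$ map onto $H^0(X_Q,\Ocal(1,2))$, with kernel spanned by the two equations. The three line bundles involved have no higher cohomology, so these properties persist under small deformations of $(X_Q,\hh,\ff)$. By the local Torelli theorem, the period map is therefore a submersion on $\Vcal^o$.

\begin{lemma}\label{lem:divisor}
Let $Y\subset\Vcal$ be a prime divisor and let $Q\in Y$ be very general. Then the following hold.
\begin{itemize}
\item[(1)] $X_Q$ has at most a node, and all algebraic vectors are proportional.
\item[(2)] If some $\lambda\in\Sigma_k$ is algebraic, then $X_Q$ is smooth, its fibres are integral, and $\lambda$ is the projection of a section of degree $k$. In particular $k\geq0$.
\item[(3)] No vector of $\Sigma'$ is algebraic.
\end{itemize}
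\end{lemma}

\begin{proof}
{\bf (1)} The divisor $Y$ dominates the space of one of the two equations. We may thus assume that this equation defines a smooth threefold and that the other is a general point of a divisor in a very ample linear system. The existence of Lefschetz pencils gives the first claim.

By the Torelli theorem and the remarks above, the fibres of the period map lie in countable unions of orbits of $GL_2\times GL_2\times GL_4$. These orbits have dimension at most $22$. Hence the periods of $Y$ depend on at least $39-22=17$ parameters, which gives the second claim.

{\bf (2)} A node or a non-integral fibre gives a class $D$ with $D^2=-2$ and $D\cdot\ff=0$. Its projection has square $-2$. This contradicts (1), because $(2k+7)/8$ is not a rational square.

Now let $D$ be the lift of $\lambda$ with $D^2=-2$ and $D\cdot\ff=1$. It is effective, so it is the sum of a section and $r$ fibres. Then $D^2=2r-2$, and $r=0$.

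{\bf (3)} If $R_0(Q)=0$, there is a section of degree $0$. The claim then follows from (1), because $7/4$ is not a square.

If $R_0(Q)\neq0$, then $X_Q$ is isomorphic to the quartic $Q_1Q_4=Q_2Q_3$. The class $2\hh-\ff$ is nef, being the fibre class of the morphism $(Q_1:Q_3)=(Q_2:Q_4)$. An algebraic vector of $\Sigma'$ lifts to a divisor class $D$ with $D\cdot\ff=2$ and $D^2=a-2$. Adding a multiple of $\ff$, we may assume that $a$ is $0$ or $2$.

If $a=0$, then $D$ is effective and $D\cdot(2\hh-\ff)=-2$, which is absurd. If $a=2$, then $D$ is effective and isotropic. Reflections in $(-2)$-curves make it nef without increasing its degree. The quartic then carries a pencil of genus one curves of degree at most $2$, which is again absurd.
\end{proof}

Let $z_k$ be an equation of $\Zcal_k$. It divides $R_k$, so it is homogeneous.

\begin{proposition}\label{prop:Psi:z}
There is a constant $C_n'\neq0$, with absolute value independent of the marking, such that
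$$
\Psi_n(\omega_Q)=C_n'\prod_{k=0}^nz_k(Q)^{c_n(k)} .
$$
\end{proposition}

\begin{proof}
Along a prime divisor $Y$, each $\Sigma_k$ contains at most one algebraic vector, since $\Sigma\cap(-\Sigma)=\emptyset$. By \eqref{eq:divPsi}, Lemma~\ref{lem:divisor} and the submersivity of the period map, the two sides have the same divisor on $\Vcal^o$. Let $h$ be the logarithm of the absolute value of their ratio. It is a single-valued pluriharmonic function on $\Vcal^o$.

Near a general point of a component of the discriminant, the periods extend holomorphically to a double cover, by simultaneous resolution. By Lemma~\ref{lem:divisor}, the limit period is not on ${\rm div}\,\Psi_n$, and no $z_k$ vanishes there. So $h$ is locally bounded outside codimension two, and extends to a pluriharmonic function on $\Vcal$.

Homogeneity gives $h(sQ)=h(Q)+c\log|s|$ for a constant $c$. Letting $s\to0$, we get $c=0$ and $h=h(0)$.
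\end{proof}

Set $\Theta_2(q)=\frac12\sum_{k\geq0}(\deg z_k)q^k$. Since $\omega_{sQ}=s^{-2}\omega_Q$, Proposition~\ref{prop:Psi:z} shows that the constant term of $t^{-n}\widehat f\,\Theta_2$ is $16^{n+1}$. By \eqref{eq:Jacobi}, every power series $\phi(q)$ satisfies
\begin{equation}\label{eq:Lagrange}
\sum_{n\geq0}\bigl(\hbox{constant term in $q$ of }t^{-n}\phi\bigr)\,t^n=\frac{\phi}{(1-16t)A^2}.
\end{equation}
It follows that
\begin{equation}\label{eq:Theta2}
\Theta_2=16A^2/\widehat f .
\end{equation}

\section{Excess multiplicities of sections}

In this section $t$ is a formal variable.

\subsection{The multiplicity series of a section}
A surface \emph{of type} $e=(e_1,e_2)$ is a complete intersection $X=\{P_1=P_2=0\}\subset\PP^1\times\PP^3$, where $P_i$ has bidegree $(e_i,2)$. Put $|e|=e_1+e_2$. We call $X$ \emph{good} if it is smooth, all its fibres over $\PP^1$ are integral curves, and both quadrics $P_i(u,\cdot)$ are smooth for general $u$.

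Consider a family of good surfaces over a complex manifold $B$. The equations $P_i(u,x(u))=0$, with $\deg x\leq n$, define the zero scheme
$$
Z_n\subset\PP^{4n+3}\times B
$$
of a section of $\Ocal(2)^{4n+2+|e|}$. Let $[Z_n]^\vir$ be the localized Euler class of this section \cite[Sect.~14.1]{Fu}, taken in rational Borel--Moore homology. Its complex dimension is $\dim B+1-|e|$.

A point of $Z_n$ has the form $x=p\sigma$, where $\sigma$ is a section of some degree $k\leq n$ and $p$ is a binary form of degree $n-k$. We call $\sigma$ the \emph{underlying section}. The scheme ${\rm Sec}_k$ of sections of degree $k$ is open in $Z_k$.

\begin{lemma}\label{lem:proper}
The scheme ${\rm Sec}_k$ is proper over $B$. Consequently the underlying section is a continuous function on $Z_n$.
\end{lemma}

\begin{proof}
Take a family of sections over a punctured disc. Its closure $D$ is a Cartier divisor in a smooth threefold, which is fibred by a map $\pi$ over the product of $\PP^1$ and the disc. The fibres are integral of arithmetic genus one, and $\Ocal(D)$ has degree one on them. Hence $\pi_*\Ocal(D)$ is a line bundle whose formation commutes with base change. Its canonical section vanishes exactly where $D$ contains a fibre. This is a finite set, so it is empty. Thus $D$ is a section.
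\end{proof}

Assume now that $\dim B=|e|-1$ and that $\sigma$ is an isolated point of ${\rm Sec}_k$, of length $\nu(\sigma)$. The points $p\sigma$ form a connected component $\PP^{n-k}$ of $Z_n$. Let $\mu_n(\sigma)$ be the degree of the part of $[Z_n]^\vir$ on this component, and set
$$
N_\sigma(t)=\sum_{n\geq k}\mu_n(\sigma)\,t^n=\nu(\sigma)\,t^k+\cdots .
$$
The goal of this section is the following result.

\begin{proposition}\label{prop:mult}
There are power series $\beta=1+O(t)$ and $\widetilde q=t+O(t^2)$ such that, for every such family and every isolated section $\sigma$ of degree $k$,
$$
N_\sigma=\nu(\sigma)\,I(t)^2\,\beta^{|e|}\,\widetilde q^{\,k}.
$$
\end{proposition}

\begin{lemma}\label{lem:universal}
If $k\leq1$, or if $e_1,e_2\geq2k$, then $N_\sigma/\nu(\sigma)$ depends only on $e$ and $k$.
\end{lemma}

\begin{proof}
For every morphism $\sigma\colon\PP^1\to\PP^3$ of degree $k$, the map $P_i\mapsto P_i(u,\sigma(u))$ is onto $H^0(\Ocal(e_i+2k))$. This is clear if $k\leq1$. In the other case it follows by choosing two coprime quadratic expressions in $\sigma$.

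Over the space of all good equations, ${\rm Sec}_k$ is therefore an open subset of a vector bundle over the space of morphisms. It is a connected manifold of the expected dimension. The part of $[Z_n]^\vir$ lying over it pushes forward to a multiple $\mu[{\rm Sec}_k]$. Gysin pullback to $B$ commutes with proper push-forward, so $\mu_n(\sigma)=\mu\,\nu(\sigma)$.
\end{proof}

\subsection{A gluing formula}
For $\delta$ in a disc $\Delta$, let $C_\delta=\{uw=\delta\}\subset\PP^1\times\PP^1$. Then $C_0=C'\cup C''$, where $C'$ has coordinate $u$ and $C''$ has coordinate $w$. Let $\Acal_n\to\Delta$ parametrize the triples $(C,{\mathcal L},x)$ of the following kind.
\begin{itemize}
\item[(i)] $C$ is $C_\delta$, or is obtained from $C_0$ by replacing the node with a chain of rational curves.
\item[(ii)] ${\mathcal L}$ is a line bundle of total degree $n$, positive on each inserted curve.
\item[(iii)] $x\in H^0(C,{\mathcal L})^4$ has finitely many zeros, none of them at a node.
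\end{itemize}
This is the base change, along $\Delta\to|\Ocal(1,1)|$, of the stack of $\frac1{n+1}$-stable quasimaps of genus $0$ and degree $(1,1,n)$ to $\PP^1\times\PP^1\times\PP^3$, for the polarization $(2n+3,2n+3,1)$. By \cite[Th.~7.1.6]{CKM}, it is a Deligne--Mumford stack, proper over $\Delta$. Since $H^1(C,{\mathcal L})=0$, it is smooth, and $\delta$ is locally the product of the smoothing parameters of the nodes.

The fibre of $\Acal_n$ over $\delta\neq0$ is $\PP^{4n+3}$. The fibre over $0$ is reduced, with components
$$
\Acal'_{n'}\times_{\PP^3}\Acal''_{n''},\qquad n'+n''=n .
$$
Here $\Acal'_{n'}$ parametrizes the same data on $C'$, with a possibly empty chain attached at $u=0$ and a marked point at its free end, where $x$ does not vanish. Evaluation at that point is a map $\ev\colon\Acal'_{n'}\to\PP^3$. It is a submersion, being $GL_4$-equivariant. The stack $\Acal''_{n''}$ is defined in the same way.

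Suppose that we are given equations $P_1=P_2=0$ on $C_\delta\times\PP^3$, depending on $\delta$ and on $b\in B$. Assume that for $\delta=0$ they define good surfaces $X'$ and $X''$ over $C'$ and $C''$, with a smooth common fibre $E_b$. We allow $X''$ to depend on one more parameter that does not affect $X'$. Let $\Ecal\subset\PP^3\times B$ be the union of the curves $E_b$. For small $\delta\neq0$ the equations define good surfaces, since the fibres near the node are smooth.

Lemma~\ref{lem:proper} remains true when $\delta$ is included among the parameters. Away from the node the proof is the same. At the node, the base is smooth or has a singularity of type $A$, and a rational section extends because $E_b$ contains no rational curve. For the same reason, every solution is constant, as a map to $\PP^3$, on the inserted curves.

The equations give a section of the vector bundle with fibre $\bigoplus_iH^0(C,{\mathcal L}^2\otimes M_i)$, where $M_i$ is the line bundle on $C_\delta$ in which the coefficients of $P_i$ lie. They give similar sections on $\Acal'_{n'}$ and $\Acal''_{n''}$, with zero loci $Z'_{n'}$ and $Z''_{n''}$. We claim that, as classes on $\Ecal$,
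\begin{equation}\label{eq:glue}
\ev_*\bigl([Z_n]^\vir|_{\delta=0}\bigr)=\sum_{n'+n''=n}\ev_*[Z'_{n'}]^\vir\cdot\ev_*[Z''_{n''}]^\vir .
\end{equation}

Indeed, the two pointed bundles map onto $\ev^*\Ocal(2)^2$, with kernels $W'$ and $W''$. On the fibre product, the glued bundle maps onto $\ev^*\Ocal(2)^2$ with kernel $W'\oplus W''$. In all three cases the image of the section cuts out $\ev^{-1}(\Ecal)$ transversally. The three virtual classes are therefore the localized Euler classes of $W'$, $W''$ and $W'\oplus W''$ on these inverse images. The third is the Gysin pullback of the product of the first two along the diagonal of $\Ecal$. This proves \eqref{eq:glue}. The argument applies separately to each open and closed part determined by the underlying sections.

\subsection{Proof of Proposition~\ref{prop:mult}}
For an isolated section $\sigma$, choose the coordinate $u$ so that the two quadrics at $u=0$ and their intersection are smooth, and shrink $B$ accordingly. Let $N_\sigma^\bullet$ be the series defined like $N_\sigma$, with $Z'_n$ in place of $Z_n$.

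\emph{(Step 1)} For the product surface $\PP^1\times E$, write $\sum_n\ev_*[Z'_n]^\vir t^n=I^\bullet(t)[E]$. We show that $I^\bullet=I$.

Glue two copies of the product surface. By \eqref{eq:glue} and deformation invariance, the coefficient of $t^n$ in $(I^\bullet)^2$ is the degree of $[Z_n]^\vir$ over $E$, where $Z_n$ is supported on $\PP^n\times E$. We compute it by localization \cite{GP} for the $\CC^*$-action that scales $u$. The fixed components are $\{u^r\}\times E$ for $0\leq r\leq n$. The moving weights of the ambient tangent space are $l-r$ for $0\leq l\leq n$, $l\neq r$, each four times. Those of the bundle are $l-2r$ for $0\leq l\leq2n$, $l\neq2r$, each twice. Hence the degree is
$$
\sum_{r=0}^n\frac{\bigl((2r)!\,(2n-2r)!\bigr)^2}{\bigl(r!\,(n-r)!\bigr)^4}.
$$
So $(I^\bullet)^2=I^2$. Both series have constant term $1$, and thus $I^\bullet=I$.

\emph{(Step 2)} Glue the given family to the product surfaces $C''\times E_b$, by using the same equations for all $\delta$. For $\delta\neq0$ we recover the given family. Hence \eqref{eq:glue} yields
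\begin{equation}\label{eq:cap}
N_\sigma=N_\sigma^\bullet\,I .
\end{equation}

\emph{(Step 3)} Let $\sigma$ lie over $b=0$, and let $\ell\in\{0,1\}$. If $\ell=0$, put $y=\sigma(0)\in E_0$. If $\ell=1$, choose a line through $\sigma(0)$ on the quadric $P_2(0,\cdot)=0$, and let $y$ be its second point of intersection with $E_0$. Let $P$ be a general quadratic form vanishing at $y$, and let
$$
X''=\{P_1(0,x)+wP(x)=P_2(0,x)=0\}.
$$
This is a smooth quadric blown up at eight distinct points of $E_0$. No two of them lie on a line of the quadric and no four are coplanar. So $X''$ is good of type $(1,0)$. It has a section $\sigma''$ of degree $\ell$ with $\sigma''(0)=\sigma(0)$, namely the exceptional curve over $y$ or the chosen line. It is a $(-1)$-curve, so $\nu(\sigma'')=1$. By Lemma~\ref{lem:universal},
$$
\beta_\ell:=N_{\sigma''}/I^2=t^\ell+\cdots
$$
is independent of all choices.

Replace $P$ by $P+\epsilon\widetilde P$, where $\widetilde P(y)\neq0$. The section $\sigma''$ deforms with $(b,\epsilon)$, and its value at $w=0$ identifies the $(b,\epsilon)$-space locally with $\Ecal$. On $C_\delta$ consider the equations
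$$
P_1(u,x)+w\,(P+\epsilon\widetilde P)(x)=P_2(u,x)=0 .
$$
For fixed small $\delta\neq0$, they define a family of good surfaces of type $(e_1+1,e_2)$ over the $(b,\epsilon)$-space, which has dimension $|e|$. The pair $(\sigma,\sigma'')$ is an isolated section for $\delta=0$. It deforms to finitely many isolated sections $\sigma_1,\ldots,\sigma_r$ of degree $k+\ell$.

The part of $\sum_n\ev_*[Z''_n]^\vir t^n$ belonging to $\sigma''$ is $N^\bullet_{\sigma''}$ times the fundamental class of an open subset of $\Ecal$. So conservation of number, \eqref{eq:glue} and \eqref{eq:cap} give
\begin{equation}\label{eq:step}
\sum_iN_{\sigma_i}=N_\sigma^\bullet N^\bullet_{\sigma''}=N_\sigma\,\beta_\ell .
\end{equation}
In particular $\sum_i\nu(\sigma_i)=\nu(\sigma)$. By symmetry, the same holds with $e_2$ increased in place of $e_1$.

\emph{(Step 4)} Set $\beta=\beta_0$ and $\widetilde q=\beta_1/\beta_0$. Start from a section of degree $0$ on a surface of type $(1,0)$, whose series is $I^2\beta$. Apply Step 3 to it and to all the resulting sections, $k$ times with $\ell=1$ and any number of times with $\ell=0$. By \eqref{eq:step} and Lemma~\ref{lem:universal}, the proposition holds whenever $e_1,e_2>2k$.

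For an arbitrary $\sigma$, apply Step 3 with $\ell=0$ until the type is in this range. After $r$ steps, \eqref{eq:step} gives $N_\sigma\beta^r=\nu(\sigma)I^2\beta^{|e|+r}\widetilde q^{\,k}$. Dividing by $\beta^r$ completes the proof. \qed

\section{An algebraic expression of $\Psi_n$}

We determine $\widetilde q$ by comparing two applications of B\'ezout's theorem.

\subsection{Rational elliptic surfaces}
Let $X$ be a good surface of type $(1,0)$, and let $\Theta_1(q)=\sum_\sigma q^{\deg\sigma}$, summed over its sections. Here $Z_n$ is cut out by $4n+3$ quadrics in $\PP^{4n+3}$. So Proposition~\ref{prop:mult} gives
\begin{equation}\label{eq:bezout1}
I^2\beta\,\Theta_1(\widetilde q)=\sum_{n\geq0}2^{4n+3}t^n=\frac{8}{1-16t}.
\end{equation}
The counterpart of the next lemma for pencils of plane cubics appears in \cite{HSS}.

\begin{lemma}\label{lem:Theta1}
One has $\Theta_1^2=64/\widehat f$.
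\end{lemma}

\begin{proof}
On $X$ we have $\hh^2=2$, $\hh\cdot\ff=4$ and $\ff=-K_X$. Every class of fibre degree one is congruent modulo $\ff$ to a unique class of square $-1$. By Riemann--Roch and the integrality of the fibres, the latter is a section. Hence the projections of the sections to $\{\hh,\ff\}^\perp\otimes\QQ$ form a coset of the lattice $\ff^\perp/\ZZ\ff\cong\EE_8$.

A section of degree $k$ projects to a vector of square $-(4k+7)/8$. The theta series of the coset is thus
$$
\vartheta(\tau)=q^{7/16}\,\Theta_1(q^{1/4}).
$$
By Poisson summation, $\vartheta|S$ is a power series in $q$. So $\vartheta^2$ has weight $8$ and character $\chi$ for $\Gamma$, and $\vartheta^2g_0$ is a $\Gamma$-invariant function. It is holomorphic on $\mathfrak H$ and at the cusps $\infty$ and $0$. By \eqref{eq:cusps}, its order at the third cusp is at least $-1/2$, hence at least $0$. It is therefore constant. Its value is $64$, since $X$ has eight sections of degree $0$.
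\end{proof}

\subsection{Proof of Theorems~\ref{thm:1} and~\ref{thm:2}}
Let $Y$ be a component of $\{R_n=0\}$, and let $B$ be a small disc transversal to $Y$ at a very general point $Q$. Then $X_Q$ has a section, so it is smooth with integral fibres by Lemma~\ref{lem:divisor}. It is good. Indeed, if one equation defined a singular quadric for every $u$, the threefold it defines would be singular along a curve, and this curve would meet the ample divisor defined by the other equation.

A section $\sigma$ of $X_Q$ has normal bundle $\Ocal(-2)$. Since the period map is a submersion, its class does not remain of type $(1,1)$ to first order along $B$. Hence $\sigma$ is isolated and $\nu(\sigma)=1$. By Lemma~\ref{lem:divisor}, there is at most one section of each degree.

The universal zero locus of $4n+4$ quadrics in $\PP^{4n+3}$ is smooth and maps birationally onto the resultant hypersurface \cite[Ch.~3, 13]{GKZ}. Pulling back to $B$, we find that the order of $R_n$ along $Y$ is the degree of $[Z_n]^\vir$. Proposition~\ref{prop:mult} now gives
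\begin{equation}\label{eq:divR}
\sum_{n\geq0}{\rm div}(R_n)\,t^n=I^2\beta^2\sum_{k\geq0}\Zcal_k\,\widetilde q^{\,k}.
\end{equation}
Taking degrees, we get
\begin{equation}\label{eq:bezout2}
I^2\beta^2\,\Theta_2(\widetilde q)=\sum_{n\geq0}(n+1)16^{n+1}t^n=\frac{16}{(1-16t)^2}.
\end{equation}

Divide the square of \eqref{eq:bezout1} by \eqref{eq:bezout2}. By Lemma~\ref{lem:Theta1} and \eqref{eq:Theta2}, the result is $I(t)^2=A(\widetilde q)^2$. Since $A=1+4q+\cdots$, this equation determines $\widetilde q$. By \eqref{eq:Jacobi}, $\widetilde q$ is the inverse function $q(t)$ of the modular function $t(q)$.

Substituting \eqref{eq:Theta2} and \eqref{eq:bezout2} into \eqref{eq:divR}, we obtain
\begin{equation}\label{eq:final}
\sum_{n\geq0}{\rm div}(R_n)\,t^n=\frac{\widehat f}{(1-16t)^2A^2}\sum_{k\geq0}\Zcal_k\,q^k .
\end{equation}
Since $A^2/f_0=\eta(2\tau)^{16}\eta(4\tau)^{16}/\eta(\tau)^{12}$, this is Theorem~\ref{thm:2}.

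Finally, multiply \eqref{eq:final} by $1-16t$ and apply \eqref{eq:Lagrange} to $\phi=\widehat f q^k$. The constant term of $t^{-n}\widehat fq^k$ is $c_n(k)$, so
$$
{\rm div}(R_n)-16\,{\rm div}(R_{n-1})=\sum_{k=0}^nc_n(k)\,\Zcal_k .
$$
Together with Proposition~\ref{prop:Psi:z}, this proves Theorem~\ref{thm:1}. \qed

\section{Borcherds products of dimension at most ten}

Let $L$ be as in Theorem~\ref{thm:3}, and set $V=L\otimes\QQ$. By the Hasse--Minkowski theorem there is a negative definite space $K$ with $V\oplus K\cong\TT\otimes\QQ$. Its dimension is $2\kappa=18-m\geq8$. If $m=10$, we have $K=\EE_8\otimes\QQ$.

\subsection{Theta series}
For $\varphi\in\Scal(V\oplus K)$, define an $\Scal(V)$-valued function on $\mathfrak H$ by
$$
\theta(\varphi)(x)=\sum_{y\in K}\varphi(x+y)\,q^{-y^2/2},\qquad x\in V.
$$
For $\Scal(V)$-valued forms, write $G\|\gamma=\rho(\gamma)^{-1}(G|\gamma)$. In the weights $\kappa$ and $\kappa-8$ used below, this is an action of $SL_2(\ZZ)$. The theta transformation formula reads
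\begin{equation}\label{eq:theta}
\theta(\varphi)\|\gamma=\theta(\rho(\gamma)^{-1}\varphi).
\end{equation}

Let $j\colon V\oplus K\to\TT\otimes\QQ$ be an isometry. We may assume that it maps $\Omega_L^+$ into $\Omega_\TT^+$, since composing with $-1$ on $\UU$ does not change $F_n\circ j$. Then $\theta(F_n\circ j)$ is an input for a lattice in $V$. By \eqref{eq:B}, the divisor attached to it is that of $\Psi_n|j$ (cf.\ \cite{Ma}).

We use two known results. The first is due to Nebe, Rains and Sloane \cite[Th.~5.5.7]{NRS} and to Skoruppa; see \cite[Sect.~1]{ES}.

\begin{lemma}\label{lem:NRS}
If a finite quadratic module has an isotropic subgroup $H$ with $H=H^\perp$, then the invariants of its Weil representation are spanned by the characteristic functions of such subgroups.
\end{lemma}

The second is a case of the non-vanishing theorem for theta lifts of Rallis \cite{Ra} and Li \cite{Li}. We recall the argument.

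\begin{lemma}\label{lem:Rallis}
Every scalar cusp form of weight $\kappa$ on a congruence subgroup is of the form $\sum_{y\in K}\varphi(y)q^{-y^2/2}$ with $\varphi\in\Scal(K)$.
\end{lemma}

\begin{proof}
By Siegel's formula, the Eisenstein part of a theta series of $K$ is again a theta series of $K$. It is thus enough to show that no cusp form $g\neq0$ is orthogonal to all theta series. The forms with this property make up a representation of the finite adelic metaplectic group. So we may assume that $g$ is a pure tensor in an irreducible cuspidal representation.

Since $\dim K>6$, the Rallis inner product formula expresses the square norm of the theta lift of $g$ to $O(K)$ as an absolutely convergent product of local integrals
$$
\int\langle\gamma\varphi_p,\varphi_p\rangle\,\overline{\langle\gamma g_p,g_p\rangle}\,d\gamma .
$$
At the real place take the Gaussian. The two matrix coefficients are then proportional, and the integral is positive.

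At a finite place, $K\otimes\QQ_p$ contains two hyperbolic planes. The Weil representation therefore has a mixed model in which $SL_2(\QQ_p)$ acts through translation on $2\times2$ matrices. Choosing $\varphi_p$ supported near the identity matrix, we can make the first matrix coefficient the characteristic function of a small open subgroup fixing $g_p$, up to the metaplectic centre. The integral is then positive. We do this at a sufficiently large finite set of primes and find that the lift is not zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:3}}
Let ${\mathcal R}$ be the complex span of all the forms $\theta(F_n\circ j)$. We show that it contains every input for $L$. For a form $G$ invariant under $\Gamma$, put $\Tr\,G=\sum_{\gamma\in\Gamma\backslash SL_2(\ZZ)}G\|\gamma$.

\emph{(Step 1)} Suppose that $\varphi\in\Scal(V\oplus K)$ satisfies $\rho(\gamma)\varphi=\chi(\gamma)\varphi$ for $\gamma\in\Gamma$. We show that $\Tr(g_n\theta(\varphi))\in{\mathcal R}$.

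Choose a lattice $N\subset V\oplus K$, contained in a copy of $\TT$, such that $\varphi\in\CC[D_N]$. By \eqref{eq:translates}, the twelve translates of $v$ are linearly independent. So they span the representation induced from $\chi$, and there is an equivariant map $\iota\colon\CC[D_\TT]\to\CC[D_N]$ with $\iota(v)=\varphi$. By \eqref{eq:theta},
$$
\Tr(g_n\theta(\varphi))=4\,\theta(\iota F_n).
$$
The map $\iota$ is an invariant of the Weil representation of $D_\TT(-1)\oplus D_N$. The copy of $\TT$ containing $N$ gives a self-dual isotropic subgroup of this module. By Lemma~\ref{lem:NRS}, it suffices to treat the case where $\iota$ is given by the characteristic function of such a subgroup $H$.

If $H\cap D_\TT\neq0$, then $H$ contains $(2,0)$, the only isotropic element of order two in $D_\TT$. The projection of $H$ to $D_\TT$ then lies in $\{d\hbox{ even}\}$. Hence $\iota(v)=0$ and $\iota F_n=0$.

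If $H\cap D_\TT=0$, put $H_0=H\cap D_N$. Then $H$ defines an isometry $H_0^\perp/H_0\cong D_\TT$. By \cite[Th.~1.14.2]{Ni}, it is induced by an isometry $j$ onto $\TT$ from the overlattice of $N$ defined by $H_0$. Then $\iota F_n=F_n\circ j$, as required.

\emph{(Step 2)} Let $G'$ be a $\Gamma$-invariant weakly holomorphic form of weight $\kappa-8$, with values in $\CC[D_L]$, that vanishes at the cusps $0$ and $2$. We show that $\Tr\,G'\in{\mathcal R}$.

Let $\Fcal$ be the vector bundle, on the modular curve $\PP^1$ of $\Gamma$, whose sections are the $\CC[D_L]$-valued cusp forms $U$ of weight $\kappa$ with $U\|\gamma=\chi(\gamma)U$. By Lemma~\ref{lem:Rallis} and averaging over $\Gamma$, every global section of $\Fcal$ is a series $\theta(\varphi)$ as in Step 1.

The group $H^1(\Fcal(-\infty))$ is dual to the space of forms of weight $2-\kappa$, with the dual multiplier, that have a pole of order at most one at $\infty$ and are holomorphic elsewhere. Multiplication by $(tA^2)(\tau/4)$ turns them into holomorphic forms of weight $4-\kappa$. If $m\leq9$, this weight is negative, so the group vanishes. Then $\Fcal$ is a sum of line bundles of non-negative degree, and is globally generated.

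If $m=10$, the weight is zero. Split $\CC[D_L]$ into the $\chi$-eigenspace of $\Gamma$ and its complement. The argument above applies to the complement. On the eigenspace the components of $U$ are scalar forms of weight $4$ for $\Gamma$, and there we enlarge $\Fcal$ by allowing all holomorphic forms. This gives a sum of copies of $\Ocal(2)$. The sections of each copy are spanned by $E_4(\tau)$, $E_4(\tau/2)$ and $E_4(\tau/4)$, which are theta series of lattices in $K=\EE_8\otimes\QQ$. So $\Fcal$ is again globally generated by series $\theta(\varphi)$ as in Step 1.

Put $s=1/t(\tau/4)$. By \eqref{eq:cusps}, $G'/g_0$ is a section of $\Fcal$ over $\PP^1\setminus\{\infty\}={\rm Spec}\,\CC[s]$. It is therefore a finite sum $\sum_ns^n\theta(\varphi_n)$. Thus $G'=\sum_ng_n\theta(\varphi_n)$, and Step 1 applies.

\emph{(Step 3)} Let $r\geq1$ and $p=s^r(s-16)^r$. We show that there is $h\in p\,\CC[s]$ with $\Tr\,h=1$.

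The trace maps $p\,\CC[s]$ into the ring $\CC[J]$ of polynomials in the modular invariant. Every linear form on $\CC[J]$ is the residue against a formal differential $\xi=\sum_{l\geq0}b_lq^l\,dq/q$. Suppose that $\xi$ annihilates the image. The elements of $p\,\CC[s]$ vanish at the cusps $0$ and $2$, so ${\rm Res}_\infty(s^np\,\xi)=0$ for all $n\geq0$. This means that $p\,\xi\in\CC[s]\,ds$.

Hence $\xi$ is a holomorphic differential on $\mathfrak H$, invariant under $\Gamma$ and under $T$. These generate $SL_2(\ZZ)$, which has no holomorphic modular form of weight $2$. So $\xi=0$, and the trace is surjective.

\emph{(Step 4)} Let $G$ be the input of $\Psi$. Take $h$ as in Step 3, with $r$ larger than the order of the pole of $G$. Step 2 applies to $hG$ and gives
$$
G=\Tr(hG)\in{\mathcal R}.
$$
The principal parts of $G$ and of the forms $\theta(F_n\circ j)$ are integral. So a positive multiple of the principal part of $G$ is an integral combination of the others. By \eqref{eq:B}, there is a product $\prod_i(\Psi_{n_i}|j_i)^{a_i}$ with the same divisor as some power $\Psi^M$.

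Their ratio is an automorphic form without zeros or poles for an arithmetic group. Since $m\geq3$, its character has finite order, and the Koecher principle applies to it and to its inverse. Hence it is constant. \qed

\end{document}
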